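\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\M{\mathcal{M}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\G{\mathcal{G}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}
\title[Discretization and spectrum without curvature]{Approximation of the spectrum of a manifold without curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the eigenvalues and eigenfunctions of a closed Riemannian manifold are approximated, at a power rate, by those of a weighted graph on any fine net, with an error that involves no curvature bound. It depends only on the dimension, on the ratio of the diameter to the injectivity radius, and on a bound $\Vol B(x,r)\le Ar^n$. For surfaces, the injectivity radius and the area suffice. In the same class, the spectrum is H\"older continuous for the Gromov--Hausdorff distance. The proof rests on a local and quantitative form of the Burago--Ivanov theorem on tori without conjugate points.
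\end{abstract}
\maketitle

\section{Introduction}

Aubry \cite{Au} and Burago, Ivanov and Kurylev \cite{BIK} approximated the spectrum of a closed Riemannian manifold by the spectrum of a finite graph, with an error controlled by the diameter, the injectivity radius and the sectional curvature. We prove that uniform approximation holds without any assumption on the curvature. The result has two features.
\begin{enumerate}
\item The curvature bound is replaced by an upper bound on the volume of balls. This condition is stable under bi-Lipschitz changes of the metric, and for surfaces it follows from a bound on the area.
\item The relative error on an eigenvalue $\lambda$ is a power of the ratio between the scale of the graph and the wavelength $\lambda^{-1/2}$, with constants independent of the index.
\end{enumerate}

\subsection{Definitions and notations}
Manifolds are smooth, closed and connected, of dimension $n\ge2$. We write $\delta_M$ for the diameter, $i_M$ for the injectivity radius, $|E|$ for the volume of a set, and $0=\lambda_0(M)<\lambda_1(M)\le\cdots$ for the eigenvalues of the Laplacian $\Delta$. The volume of the Euclidean unit ball is $\omega_n$. Let $\M(n,A)$ be the class of Riemannian $n$-manifolds such that
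$$\delta_M\le A\,i_M\qquad\text{and}\qquad |B(x,r)|\le Ar^n\quad\text{for all }x\in M,\ r>0 .$$
It is invariant under scaling.

We use the graphs of \cite{BIK}. A \emph{discretization} $\Gamma$ of mesh $h$ and range $\rho$ consists of points $x_1,\dots,x_N$ and a partition of $M$ into sets $V_i\subset B(x_i,h)$ of volumes $\mu_i>0$. For $u\in\R^N$ put
$$\|u\|^2=\sum_i\mu_iu_i^2,\qquad q_\Gamma(u)=\frac{n+2}{\omega_n\rho^{n+2}}\sum_{(i,j):\,d(x_i,x_j)<\rho}\mu_i\mu_j(u_i-u_j)^2 .$$
The associated operator is $\Delta_\Gamma$, with eigenvalues $\lambda_0(\Gamma)\le\dots\le\lambda_{N-1}(\Gamma)$. We identify $\R^N$ with the subspace of $L^2(M)$ of functions constant on each $V_i$, and $P$ is the orthogonal projection onto it.

For $r\le i_M$, let $\mathbb B_r$ be the ball of radius $r$ in $T_xM$. We measure how far $B(x,r)$ is from being Euclidean by
$$J(x,r)=\frac1r\,d_{GH}\bigl(B(x,r),\mathbb B_r\bigr)+\frac1{r^n}\sup_F\Bigl|\int_{B(x,r)}F-\int_{\mathbb B_r}F\circ\exp_x\Bigr| .$$
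The supremum is over the functions $F:B(x,r)\to[-1,1]$ such that at least one of $F$ and $F\circ\exp_x$ is $\frac1r$-Lipschitz.

\subsection{Main results}
For all $n$ and $A$ there are constants $C,\alpha>0$, depending only on $n$ and $A$, for which the next four theorems hold.

\begin{theorem}\label{valp}
Let $M\in\M(n,A)$, let $\Gamma$ be a discretization of mesh $h$ and range $\rho$, and let $k\ge1$. If
$\varepsilon_k:=\frac h\rho+\bigl(\rho^2\lambda_k(M)\bigr)^\alpha\le\frac1C$,
then $k<N$ and
$$|\lambda_k(\Gamma)-\lambda_k(M)|\le C\varepsilon_k\,\lambda_k(M).$$
\end{theorem}

\begin{theorem}\label{vecp}
For every $M\in\M(n,A)$, every discretization $\Gamma$ and every $0<\ell\le i_M$,
\begin{equation}\label{resolvent}
\bigl\|(1+\ell^2\Delta)^{-1}-(1+\ell^2\Delta_\Gamma)^{-1}P\bigr\|_{L^2\to L^2}\le C\Bigl(\frac h\rho+\Bigl(\frac\rho\ell\Bigr)^{2\alpha}\Bigr).
\end{equation}
If $\lambda_{k+1}(M)\ge(1+\gamma)\lambda_k(M)$ with $k\geq1$ and $C\varepsilon_k\le\gamma\le1$, then the orthogonal projections onto the first $k+1$ eigenfunctions of $\Delta$ and of $\Delta_\Gamma$ differ in norm by at most $C\varepsilon_k/\gamma$.
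\end{theorem}

The next result involves distances only. No closeness of the measures is assumed.

\begin{theorem}\label{GH}
If $M,M'\in\M(n,A)$ and $d_{GH}(M,M')^2\lambda_k(M)\le1/C$, then
$$|\lambda_k(M')-\lambda_k(M)|\le C\bigl(d_{GH}(M,M')^2\lambda_k(M)\bigr)^\alpha\lambda_k(M).$$
\end{theorem}

All three follow from a curvature-free substitute for the Rauch comparison theorem.

\begin{theorem}\label{reg}
If $M\in\M(n,A)$, $x\in M$ and $0<r\le R\le i_M$, then
$$\fint_{B(x,R)}J(y,r)\,dy\le C\Bigl(\frac rR\Bigr)^\alpha .$$
\end{theorem}

\begin{remark}
Given a lower bound on $i_M$, each of the following puts $M$ in a fixed class $\M(n,A)$:
\begin{enumerate}
\item[(a)] a lower Ricci bound and a diameter bound (by Bishop's inequality);
\item[(b)] an \emph{upper} sectional curvature bound and a volume bound (by the monotonicity in G\"unther's inequality, and by \eqref{ahlfors} for the diameter);
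\item[(c)] a bound $L^{-1}g_0\le g\le Lg_0$ for a fixed metric $g_0$;
\item[(d)] a bound on the area, when $n=2$ (Proposition \ref{surf}).
\end{enumerate}
To our knowledge, uniform convergence is new in cases (b), (c) and (d), even without a rate.
\end{remark}

\begin{remark}
The injectivity radius cannot be dropped, even in case (c). On a flat torus $(\mathbb T^2,g_0)$, take $g_j=f_j^2g_0$ with $\frac12\le f_j\le1$. Choose $f_j=\frac12$ on the segments joining all pairs of points of a $\frac1j$-net, and $f_j=1$ outside a set of area $\frac1j$. The spectra tend to that of $g_0$, while the distances tend to that of $g_0/4$.
\end{remark}

\begin{remark}
Our $C$ and $\alpha$ come from compactness arguments and are not explicit. Under two-sided curvature bounds, \cite{BIK} gives a better rate. We do not know whether, for $n\ge3$, a bound on the total volume can replace the bound on the volume of balls.
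\end{remark}

\subsection{Main steps of the proof}
The main task is Theorem \ref{reg}. We use harmonic maps $\xi$ into $\R^n$, and we measure their failure to be infinitesimally isometric by an \emph{excess}. The basic mechanism is the following. If $\xi$ does not shorten geodesics at large scale, the mean of $|d\xi(v)|$ over the unit tangent bundle is at least $1$. If the mean of $|d\xi(v)|^2$ equals $1$, then $|d\xi(v)|\equiv1$.
\begin{enumerate}
\item A rough isometry with small excess is an accurate one (Section \ref{charts}). A degree argument excludes the presence of several nearby sheets.
\item Every ball contains a ball of comparable size which carries such a map (Section \ref{flat}).
\item The excess decays like a power of the scale (Section \ref{decay}). This is the central step. We smooth distance functions in the coordinates $\xi$ in such a way that the errors in the mechanism above are quadratic. On average over many scales they are a small fraction of the excess.
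\item Theorem \ref{reg} and the higher integrability of gradients allow us to compare the discrete and continuous energies (Section \ref{spectrum}).
\end{enumerate}

Convergence of discrete spectra on a fixed manifold goes back to Dodziuk and Patodi \cite{DP}. After \cite{Au,BIK}, the sectional curvature bound was weakened to Ricci bounds by Bhattacharya and Maity \cite{BM} and by Inagaki \cite{In}; the latter also replaces the injectivity radius by a lower volume bound. Continuity of the spectrum under curvature bounds is due to Fukaya \cite{Fu} and to Cheeger and Colding \cite{CC}. The stability results of \cite{BIK2,Di} need no curvature, but they concern averaging operators of fixed range and not $\Delta$.

The basic mechanism comes from the proof of the Hopf conjecture by Burago and Ivanov \cite{BI}; see also \cite{Gr}. Ivanov \cite{Iv} proved a qualitative curvature-free stability theorem for regions with almost Euclidean boundary distances. We also borrow the linear renormalization of harmonic coordinates from Cheeger and Naber \cite{CN}, stopping times from David and Semmes \cite{DS}, and monotone energies on cubes from homogenization theory \cite{AS}.

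\section{Analysis in the class $\M(n,A)$}

From now on $M\in\M(n,A)$. The letters $C$ and $c$ denote positive constants or exponents which depend only on $n$ and $A$ and may change from line to line. A ball is \emph{small} if its radius is at most $i_M/100$. We rescale freely, and $tB$ is the ball concentric with $B$ and $t$ times larger.

\subsection{Volumes and functional inequalities}
By Croke \cite[Proposition 14]{Cr}, on any closed manifold
\begin{equation}\label{ahlfors}
|B(x,r)|\ge c(n)r^n\qquad(r\le i_M/2).
\end{equation}
So $M$ is Ahlfors $n$-regular, and its balls of radius less than $\delta_M/A$ are contractible.

A closed orientable $n$-manifold which is Ahlfors $n$-regular and linearly locally contractible satisfies a weak $1$-Poincar\'e inequality, with constants depending only on these data. This is Semmes' theorem \cite{Se}; see \cite[Theorem 1.5 and Corollary 1.6]{BMW}. We apply it to $M$ or to its orientation cover, and use the self-improvement of such inequalities in geodesic spaces \cite{HK}. We get $\lambda_1(M)\ge c\,i_M^{-2}$ and, on small balls $B$ of radius $r$,
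\begin{equation}\label{poinc}
\int_B|f-f_B|^p\le Cr^p\int_B|\nabla f|^p\qquad(1\le p\le3),
\end{equation}
where $f_B$ is the mean of $f$. For $\omega=(r-d(x,\cdot))_+^{m}$ with $m\geq1$, it follows that
\begin{equation}\label{wpoinc}
\inf_{a\in\R}\int\omega\,(f-a)^2\le C(m)\,r^2\int\omega\,|\nabla f|^2 .
\end{equation}
Indeed, take $a=f_{B(x,r/2)}$ and integrate the Poincar\'e inequalities on $B(x,t)$, for $r/2\le t\le r$, against $(r-t)^{m-1}dt$.

We also use two standard consequences of doubling and \eqref{poinc}: the De Giorgi--Moser estimate, and the Meyers estimate given by Gehring's lemma (see \cite{BB}). There is $p_0\in\,]2,3]$ such that, if $f$ is harmonic on a small ball $B$ of radius $r$ and $y,z\in\frac12B$,
\begin{equation}\label{holder}
|f(y)-f(z)|\le Cr\Bigl(\frac{d(y,z)}r\Bigr)^c\Bigl(\fint_B|\nabla f|^2\Bigr)^{\frac12},\qquad
\Bigl(\fint_{\frac12B}|\nabla f|^{p_0}\Bigr)^{\frac2{p_0}}\le C\fint_B|\nabla f|^2 .
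\end{equation}

\subsection{Cubes, geodesics and coning}
We fix a system of Christ cubes \cite[Theorem 11]{Ch}. After discarding some generations, its ratio is a constant $\theta\le10^{-9}$. The cubes of generation $k$, or of \emph{size} $s=\theta^k\le\delta_M$, are disjoint open sets which cover $M$ up to a null set, and the generations are nested. Each cube $Q$ has diameter less than $s$, contains a ball $B(x_Q,cs)$, and satisfies
\begin{equation}\label{thin}
|\{y\in Q:\ d(y,M\setminus Q)\le ts\}|\le Ct^{a_0}|Q|\qquad(t>0)
\end{equation}
for a constant $a_0\in\,]0,1]$.

Let $SE$ be the set of unit vectors based in $E$, $\gamma_v$ the geodesic with initial velocity $v$, and $g^t$ the geodesic flow. The flow preserves the Liouville measure, which we normalize so that each sphere $S_x$ has mass one. For a linear map $L$ on $T_xM$ we have $\int_{S_x}|Lv|^2=\frac1n\tr LL^t$.

Suppose that the vertices of a finite $q$-dimensional complex are mapped to $M$, with adjacent vertices at distance at most $t\le c(q)i_M$. Then the map extends continuously so that the image of each simplex has diameter at most $C(q)t$. This follows by induction on the skeleta from the contractibility of balls. We call this \emph{coning}.

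\section{Harmonic charts}\label{charts}

\subsection{The excess}
For $\xi:B\to\R^q$, let $G_\xi=d\xi\,d\xi^t$ be the Gram matrix of the gradients of its components. Let $\varphi(t)=t^2/(1+t)$, a convex function comparable to $\min(t,t^2)$. For $q=n$, the \emph{excess} is
$$e(\xi,B)=\fint_B\varphi(|G_\xi-I|),$$
with the operator norm on matrices. If $e(\xi,B)\le\epsilon\le1$, then $\fint_B|G_\xi-I|\le C\sqrt\epsilon$. Hence, for any matrix $T$,
\begin{equation}\label{orth}
e(\xi,B),\ e(T\xi,B)\le\epsilon\le c\quad\Longrightarrow\quad|TT^t-I|\le C\sqrt\epsilon .
\end{equation}
Writing $|Lv|-1=\langle(L^tL-I)v,v\rangle/(|Lv|+1)$, we see that every $L:T_xM\to\R^n$ satisfies
\begin{equation}\label{sphere}
\varphi(|LL^t-I|)\le C\int_{S_x}(|Lv|-1)^2 .
\end{equation}

A map $\xi$ on a ball of radius $r$ is a \emph{$\delta$-isometry} if $\bigl||\xi y-\xi z|-d(y,z)\bigr|\le\delta r$ for all $y,z$ in the ball. A \emph{chart} is a harmonic $\delta_0$-isometry from a small ball to $\R^n$; it need not be injective. The constant $\delta_0=\delta_0(n)\le10^{-4}$ is fixed in the proof of Lemma \ref{epsreg}.

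\subsection{Limits of harmonic maps}
Let $B(x_i,1)$ be small balls in manifolds $M_i\in\M(n,A)$. Let $\xi_i:B(x_i,1)\to\R^q$ be harmonic maps of bounded energy with $\xi_i(x_i)=0$. After extraction, $(M_i,x_i,\Vol)$ converges in the pointed measured Gromov--Hausdorff sense to an Ahlfors $n$-regular space $(X,x,\mu)$. By \eqref{holder}, we may assume that $\xi_i\to\xi$ locally uniformly on $B(x,1)$.

\begin{lemma}\label{limit}
Assume that $G_{\xi_i}\Vol\to I\mu$ weakly on $B(x,1)$.
\begin{enumerate}
\item[(i)] The map $\xi$ is locally Lipschitz, and $\xi(\overline B(y,t))\supset\overline B(\xi y,t)$ whenever $d(x,y)+t<1$. In particular $\xi$ is open and $q\le n$.
\item[(ii)] If $q=n$, the fibres of $\xi$ have bounded cardinality on each compact set.
\item[(iii)] If $\xi:U\to V$ is a proper map between open sets, then $\xi_*(\mu|_U)$ has a locally constant density on $V$.
\end{enumerate}
\end{lemma}

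\begin{proof}
The Lipschitz bound follows from \eqref{holder} with $r=4d(y,z)$.

Let $w$ be a unit vector, let $0\le\psi\in C^1_c(\R^q)$, and let $\chi\geq0$ be a smooth nonincreasing function on $\R$ such that $\chi(d(y,\cdot))$ has compact support in $B(x,1)$. Let $y_i\to y$ and $d_i=d(y_i,\cdot)$. Since $w\cdot\xi_i$ is harmonic,
$$\int\chi(d_i)\,\nabla\psi(\xi_i)\cdot G_{\xi_i}w=\int|\chi'(d_i)|\psi(\xi_i)\langle\nabla d_i,\nabla(w\cdot\xi_i)\rangle\le\int|\chi'(d_i)|\psi(\xi_i)\frac{1+w\cdot G_{\xi_i}w}2 .$$
In the limit, this shows that $\int\chi(d(y,\cdot)-t)\,\psi(\xi-tw)\,d\mu$ is nondecreasing in $t$. Therefore, for every closed ball $S\subset\R^q$ and every vector $w$ with $d(x,y)+a+|w|<1$,
\begin{equation}\label{transport}
\mu\bigl(\overline B(y,a+|w|)\cap\xi^{-1}(S+w)\bigr)\ge\mu\bigl(\overline B(y,a)\cap\xi^{-1}(S)\bigr).
\end{equation}
Taking $S=\overline B(\xi y,a)$ and letting $a\to0$ gives the inclusion in (i). Since $X$ has Hausdorff dimension $n$, we get $q\le n$.

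Let $q=n$ and $d(x,y)+4a<1$. Suppose that $\xi^{-1}(z)$ has $m$ points in $B(y,a/2)$. For $S=\overline B(z,\tau)$ with $\tau$ small, the right side of \eqref{transport} is at least $cm\tau^n$. Integration over $|w|\le a$ gives $Ca^n\tau^n\ge cm\tau^na^n$. This proves (ii).

For (iii), let $\psi\in C_c^1(V)$. For large $i$, the function equal to $\psi(\xi_i)$ near the compact set $U\cap\xi^{-1}(\operatorname{supp}\psi)$, and to $0$ elsewhere, is a test function on $M_i$. Testing $\Delta\xi_i=0$ with it and passing to the limit gives $\int_U\nabla\psi(\xi)\,d\mu=0$.
\end{proof}

\subsection{Metric estimates}
We first show that a map with small excess which does not shorten distances sends most geodesics to straight lines.

\begin{lemma}\label{straight}
Let $\xi$ be a harmonic map from a small ball $B=B(x,1)$ to $\R^n$. Suppose that $e(\xi,B)\le\epsilon\le c$ and that $|\xi y-\xi z|\ge d(y,z)-\epsilon$ on $B$. Put
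$$\kappa(v)=\sup_{0\le t\le1/4}\bigl|\xi\gamma_v(t)-\xi\gamma_v(0)-t\,d\xi(v)\bigr| .$$
Then $\int_{S(\frac14B)}\kappa^2\le C\sqrt\epsilon$, and $\xi$ is a $C\epsilon^c$-isometry on $\frac1{20}B$.
\end{lemma}

\begin{proof}
For $v\in S(\frac12B)$, let $a(v)$ be the mean of $d\xi(g^tv)$ over $t\in[0,\frac12]$. The geodesic is minimizing, so $|a(v)|\ge1-2\epsilon$. Hence
$$\fint_0^{1/2}|d\xi(g^tv)-a(v)|^2dt\le\fint_0^{1/2}|G_\xi-I|(\gamma_v(t))\,dt+4\epsilon .$$
For $s\in[0,\frac14]$ we have $\kappa(g^sv)\le\int_0^{1/2}|d\xi(g^tv)-a(v)|dt+|d\xi(g^sv)-a(v)|$. We square and integrate in $s$ and $v$. The invariance of the Liouville measure gives the first claim.

Let $y,z\in\frac1{20}B$ and $w=\xi z-\xi y$, and suppose that $0<|w|\le\frac14$. Put $\tau=\epsilon^{1/(4n+4)}$. We have $|G_\xi-I|\le\tau$ on half of $B(y,\tau)$. So the vectors $v\in SB(y,\tau)$ with $|d\xi(v)-w/|w||\le3\tau$ have measure at least $c\tau^{2n-1}$. By the first claim, one of them has $\kappa(v)\le\tau$.

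The point $z'=\gamma_v(|w|)$ satisfies $|\xi z'-\xi z|\le C\tau^c$ by \eqref{holder}, and hence $d(z',z)\le C\tau^c$. Thus $|w|=d(\gamma_v(0),z')\le d(y,z)+C\tau^c$. In particular $|w|$ never equals $\frac14$. By connectedness it is always smaller.
\end{proof}

The degree argument in the next lemma is in the spirit of the Chernavskii--V\"ais\"al\"a theorem on discrete open maps \cite{Va}.

\begin{lemma}\label{epsreg}
For each $\delta>0$ there is $\eta>0$ with the following property. Let $\xi$ be a harmonic map from a small ball $B=B(x,r)$ to $\R^n$ with $e(\xi,B)\le\eta$.
\begin{enumerate}
\item[(a)] There is a ball $B'\subset B$ of radius at least $\eta r$ on which $\xi$ is a $\delta$-isometry and $e(\xi,B')\le\delta$.
\item[(b)] If $\xi$ is a chart on $B$, then it is a $\delta$-isometry on $\frac1{100}B$, and $\xi(B)\supset B(\xi x,r/2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take counterexamples $\xi_i$ with $r=1$, $\xi_i(x_i)=0$ and $\eta\to0$. Lemma \ref{limit} applies to their limit $\xi$. In a relatively compact open set, $\xi$ is open and its fibres have bounded cardinality. So it is a local homeomorphism at each point of a fibre of maximal cardinality.

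(a) Near such a point, injectivity and Lemma \ref{limit}(i) give $d(y,z)\le|\xi y-\xi z|$. So Lemma \ref{straight} applies to $\xi_i$ on a ball of fixed radius, with $\epsilon\to0$. This is a contradiction.

(b) Triangulate a neighbourhood of $\overline B(0,\frac34)$ with mesh $\delta_0$. By Lemma \ref{limit}(i), for large $i$ each vertex is within $\delta_0$ of a value of $\xi_i$. Coning gives a continuous $\sigma_i:\overline B(0,\frac34)\to B(x_i,1)$ with $|\xi_i\sigma_i-{\rm id}|\le C(n)\delta_0$. We fix $\delta_0$ so that this is less than $\frac1{100}$. Then $\xi_i\sigma_i$ has degree one over $W=B(0,\frac12)$. Thus $\xi_i$ covers $W$, and by the product formula its degree over $0$ is $\pm1$.

Let $m$ be the largest cardinality of a fibre of $\xi$ over $\frac12W$. We claim that $m=1$. The map $\xi:U=\xi^{-1}(W)\to W$ is proper. Over some ball $V\subset\frac12W$ it is a trivial covering, with sheets $U_1,\dots,U_m$. Let $o_j\in H^n_c(U;\R)$ be the class defined by $U_j$ with the orientation of $V$. We use sheaf cohomology \cite{Br}.

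By Lemma \ref{limit}(iii), sending a locally constant function $f$ to the density of $\xi_*(f\mu)$ defines a morphism of sheaves $\xi_*\R_U\to\R_W$. Since $\xi$ is proper with finite fibres, this gives a linear form
$$H^n_c(U;\R)=H^n_c(W;\xi_*\R_U)\longrightarrow H^n_c(W;\R)=\R .$$
Its value on $o_j$ is the density of $\xi_*(\mu|_{U_j})$, which is positive.

The space $X$ has arbitrarily fine covers of bounded multiplicity. Mapping to their nerves and coning, we get continuous maps $F_i:\overline U\to M_i$ within $o(1)$ of the Gromov--Hausdorff approximations. Then $\xi_iF_i\to\xi$ uniformly. Fix a large $i$, and let $o\in H^n_c(U;\R)$ be the pullback by $F_i$ of an integral generator of $H^n_c(B(x_i,\frac13))$.

This generator can be supported near any point of the ball. Choosing the image of the centre of $U_j$, we find $o=d_jo_j$, where $d_j$ is the degree of $F_i|_{U_j}$ over that point. Since $\xi_iF_i|_{U_j}$ has degree one over the centre of $V$, the product formula gives $d_j=\pm1$. The linear form above shows that the signs agree, so $o_1=\dots=o_m=\pm o\ne0$.

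The pullback by $\xi$ of the generator of $H^n_c(W)$ is $\sum o_j=\pm mo$. We can also compute it near $0$, using the linear homotopy from $\xi$ to $\xi_iF_i$. This gives $\pm o$, because $\xi_i$ has degree $\pm1$. Hence $m=1$.

Now Lemma \ref{limit}(i) gives $d(y,z)\le|\xi y-\xi z|$ on $B(x,\frac15)$. Lemma \ref{straight}, applied to $\xi_i$, yields a contradiction.
\end{proof}

Combining (b) with \eqref{orth}, we obtain the following.

\begin{corollary}\label{descent}
For each $t>0$ there is $\eta>0$ with the following property. Let $\xi$ be a chart on a ball $B$ of radius $r$, and let $B'\subset\frac1{100}B$ have radius at least $tr$. If $e(\xi,B)\le\eta$ and $e(T\xi,B')\le\eta$ for a matrix $T$, then $T\xi$ is a chart on $B'$.
\end{corollary}

We can now make these estimates quantitative. Put $K=10^8$.

\begin{proposition}\label{quant}
Let $\xi$ be a chart on $B=B(x,Ks)$ with $e(\xi,B)\le\epsilon$. Then
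$$\bigl||\xi y-\xi z|-d(y,z)\bigr|\le C\epsilon^cs\quad\text{on }B(x,100s),\qquad \fint_{B(x,s)}J(y,r)\,dy\le C\epsilon^c\quad\text{for }\theta s\le r\le s .$$
\end{proposition}

\begin{proof}
Since $J\le C$, we may assume that $\epsilon$ is small and positive. Normalize $Ks=1$ and $\xi(x)=0$.

For $y\in B'=B(x,10^{-3})$, let $t_y$ be the supremum of the $t\le\frac12$ with $e(\xi,B(y,t))>\sqrt\epsilon$, or $0$ if there is none. Then $t_y\le C\epsilon^{1/(2n)}$. Iterating Corollary \ref{descent} with $T=I$ shows that $\xi$ is a chart on $B(y,t)$ for $t_y<t\le\frac1{200}$. So $\xi$ is $2$-bi-Lipschitz on $\mathcal L=\{y\in B':t_y=0\}$, and $|G_\xi-I|\le C\epsilon^{1/4}$ there.

By Vitali's lemma, $B'\setminus\mathcal L$ is covered by balls $B(y,5t_y)$ with $\sum t_y^n\le C\sqrt\epsilon$. Their images have diameter at most $Ct_y$. By Lemma \ref{epsreg}(b), $\xi(B')$ contains $W=B(0,5\cdot10^{-4})$. Thus
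\begin{equation}\label{lusin}
|B'\setminus\mathcal L|+|W\setminus\xi(\mathcal L)|\le C\sqrt\epsilon .
\end{equation}
By the area formula, $\xi_*\Vol$ differs from Lebesgue measure on $W$ by at most $C\epsilon^c$ in total variation.

Let $f$ be $1$-Lipschitz, and extend $f\circ(\xi|_{\mathcal L})^{-1}$ to a $2$-Lipschitz function $\hat f$ on $\R^n$. By \eqref{lusin} and \eqref{holder}, $|f-\hat f\circ\xi|\le C\epsilon^c$ on $B'$. Moreover $\nabla f=d\xi^t\nabla\hat f$ a.e.\ on $\mathcal L$, so $|\nabla\hat f|\le1+C\epsilon^c$ a.e.\ on $\xi(\mathcal L)$. Mollifying at scale $\epsilon^{1/(4n)}$ gives $|\hat f(a)-\hat f(b)|\le|a-b|+C\epsilon^c$ on $\frac12W$. With $f=d(z,\cdot)$, this means that $d(y,z)\le|\xi y-\xi z|+C\epsilon^c$ on $B(x,10^{-4})$. Lemma \ref{straight} on this ball gives the first claim, and also
\begin{equation}\label{exp}
\int_{B(x,s)}\int_{|v|<s}|\xi\exp_yv-\xi y-d\xi(v)|\,dv\,dy\le C\epsilon^c .
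\end{equation}

Next fix $z\in B(x,2s)$ and $f=d(z,\cdot)$. Put $f_1=\hat f^2/2$ and $f_0(a)=|a-\xi z|^2/2$. On $W'=B(0,10s)$ we have $|f_1-f_0|\le C\epsilon^c$, and $|\nabla f_1|\le|\nabla f_0|+C\epsilon^c$ a.e.\ on $W'\cap\xi(\mathcal L)$. An integration by parts in the last term below gives
$$\int_{W'}|\nabla f_1-\nabla f_0|^2=\int_{W'}|\nabla f_1|^2-|\nabla f_0|^2-2\nabla f_0\cdot\nabla(f_1-f_0)\le C\epsilon^c .$$
Since $\nabla(f^2/2)(y)=-\exp_y^{-1}z$, we obtain
\begin{equation}\label{log}
\int_{B(x,s)\cap\mathcal L}\int_{B(y,s)}|\exp_y^{-1}z-d\xi_y^t(\xi z-\xi y)|\,dz\,dy\le C\epsilon^c .
\end{equation}

Let $y\in B(x,s)\cap\mathcal L$. Up to errors $C\epsilon^c$, the map $\xi$ identifies $B(y,r)$ with $B(\xi y,r)$, both for the distance and for the measure, and $d\xi_y$ is an isometry. This bounds the first term of $J(y,r)$. If the test function $F$ is Lipschitz, we replace it by $\hat F\circ\xi$ and use \eqref{exp}. If $F\circ\exp_y$ is Lipschitz, we use \eqref{log}. In both cases the error is bounded by $C\epsilon^c$ plus $C$ times the corresponding inner integral, uniformly in $F$.
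\end{proof}

\section{Existence of almost flat balls}\label{flat}

\begin{proposition}\label{exist}
For each $\delta>0$ there is $t>0$ such that every small ball of radius $r$ contains a ball of radius at least $tr$ which carries a harmonic $\delta$-isometry into $\R^n$ of excess at most $\delta$.
\end{proposition}

\begin{proof}
By Lemma \ref{epsreg}(a), it is enough to find a harmonic map whose excess is at most a given $\eta$. Suppose that this fails. Then for each integer $L$ there is a manifold of the class, with $i_M\ge100$, and a cube $Q_*$ of size $1$ in it with the following property: no cube of generation at most $L^3$ in $Q_*$ contains a ball of radius at least $\theta^{2L^3}$ carrying such a map.

\emph{Distance functions.} Fix a small $\tau>0$. Let $p_1,\dots,p_m$ be a $\tau$-net of $B(x_{Q_*},3)$, with $m$ bounded independently of $L$. Let $u=(u^1,\dots,u^m)$, where $u^l=d(p_l,\cdot)$. For $0<t\le1$ put
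$$\omega_t(v)=1-\frac1t\max_l\bigl(u^l\gamma_v(t)-u^l\gamma_v(0)\bigr)\ge0 .$$
If $p_l$ is within $\tau$ of $\gamma_v(0)$, then $s-u^l\gamma_v(s)$ is nondecreasing on $[0,2]$, with values in $[-\tau,\tau]$. Hence $\int_0^1\omega_t(g^sv)\,ds\le2\tau$. Integrating over $SB(x_{Q_*},3)$, we get $\int_{SQ_*}\omega_t\le C\tau$.

\emph{Choice of a scale.} Let $u_k$ be obtained by replacing $u$, in each subcube of $Q_*$ of generation $k$, by the harmonic map with the same boundary values in the $H^1$ sense. For $k<k'$,
$$\int_{Q_*}|du_{k'}-du_k|^2=\int_{Q_*}|du_{k'}|^2-\int_{Q_*}|du_k|^2,$$
and the energies are at most $m|Q_*|$. So there are $k$ and $k'=k+L^2\le L^3$ for which the left side is $O_\tau(1/L)$.

For $j\le k'$, let $G^{(j)}$ be the function equal to the mean of $G_{u_{k'}}$ on each cube of generation $j$. This is a martingale of nonnegative matrices with diagonal entries at most $1$. So for some $j\in[k,k'-L]$ we have $\int_{Q_*}|G^{(j+L)}-G^{(j)}|^2=O_\tau(1/L)$.

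Let $r=c\theta^j$ be the radius of the inner balls of generation $j$. Choose a cube $Q\subset Q_*$ of that generation on which the means of $|du_{k'}-du_k|^2$, $|G^{(j+L)}-G^{(j)}|^2$ and $\omega_{\tau r}$ are at most four times their means on $Q_*$. Let $B$ be its inner ball, and rescale the metric and the maps so that $r=1$.

Now let $L\to\infty$ along a subsequence. By the maximum principle, $u_{k'}-u\to0$ uniformly. By \eqref{poinc}, $u_k-u\to0$ in $L^2(B)$ modulo constants. The map $u_k$ is harmonic on $B$, and $G_{u_k}$ converges weakly to a constant matrix whose diagonal entries are at most $1$. Write this matrix as $UU^t$, where $U$ is an $m\times q$ matrix of rank $q$. The rows of $U$ have norm at most $1$.

Let $U'$ be a left inverse of $U$ and $\xi=U'u_k$. Then $G_\xi\to I$ weakly, so $q\le n$ by Lemma \ref{limit}. Also $G_{u_k-U\xi}\to0$ weakly, so $u-U\xi\to0$ in $L^2(\frac12B)$ modulo constants.

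\emph{The trace inequality.} It follows that
$$1-\omega_\tau(v)\le\frac1\tau|\xi\gamma_v(\tau)-\xi\gamma_v(0)|+o(1)\le\fint_0^\tau|d\xi(g^sv)|\,ds+o(1),$$
with $o(1)$ in $L^1(S(\frac14B))$. Let $\chi\geq0$ be a $C$-Lipschitz cutoff, supported in $\frac14B$ and equal to $1$ on $\frac18B$. By the invariance of the Liouville measure,
$$\int_{SM}\chi|d\xi(v)|\ge\int\chi-C\tau-o(1).$$
Here $C$ does not depend on $\tau$, because $q\le n$. Since $\int_{SM}\chi|d\xi(v)|^2=\frac qn\int\chi+o(1)$, we get
$$\int_{SM}\chi\,(|d\xi(v)|-1)^2\le\Bigl(\frac qn-1\Bigr)\int\chi+C\tau+o(1).$$
For small $\tau$ this forces $q=n$, and by \eqref{sphere} it gives $e(\xi,\frac18B)\le C\tau+o(1)<\eta$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{reg}}\label{decay}

\subsection{Good cubes}
For a cube $Q$ of size $s$, put $B_Q=B(x_Q,Ks)$. If $Q'$ is a child of $Q$, then $B_{Q'}\subset B(x_Q,2s)$.

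Let $\eta>0$ be small, and let $\delta$ be small compared with $\eta$. They are chosen in Proposition \ref{power}, and until then the constants do not depend on them. Fix a cube $Q_0$ of size $1$ with $B_{Q_0}$ small, and a harmonic $\delta$-isometry $\xi:B_{Q_0}\to\R^n$ of excess at most $\delta$. For a cube $Q\subset Q_0$, put
$$\epsilon_Q=\inf_Te(T\xi,B_Q),$$
where $T$ runs over the $n\times n$ matrices. We call $Q$ \emph{good} if $\epsilon_{Q'}\le\eta$ for all cubes $Q\subset Q'\subset Q_0$. We call it \emph{stopped} if it is not good but its parent is.

For good $Q$, the infimum is attained at an invertible matrix $T_Q$. By Corollary \ref{descent} and induction, $T_Q\xi$ is a chart on $B_Q$. To \emph{normalize at $Q$} means to replace $\xi$ by $T_Q\xi$, and to rescale $M$ and $\xi$ so that $Q$ has size $1$.

Let $\G_k$ be the set of good cubes of generation $k$. For $k\ge1$, let $\sigma_k$ be the total volume of the stopped cubes of generation $k$, and put $\sigma_0=1$. Define
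$$E_k=\sum_{Q\in\G_k}\epsilon_Q|Q|,\qquad Y_k=\sum_{i=0}^k\theta^{a_0(k-i)}\sigma_i .$$

The excess $\epsilon_Q$ sees the oscillations of $G_\xi$ at all scales below that of $Q$. We also need a number which mainly sees the scale of $Q$. For good $Q$, let $\beta_Q\geq0$ be the least number such that, after normalization at $Q$,
\begin{equation}\label{beta}
\Bigl|\int wG_\xi\Bigr|\le\beta_Q\|\nabla w\|_2+C_0\,\epsilon_Q\|w\|_\infty
\end{equation}
for all Lipschitz $w$ with compact support in $B_Q$ and $\int w=0$. The constant $C_0$ is fixed in the next proof.

\begin{lemma}\label{carleson}
We have $E_j\le CE_k$ for $j\ge k$, and $\sum_{j>k}\sigma_j\le CE_k/\eta$. Moreover $\beta_Q^2\le C\epsilon_Q$, and for all $L\ge1$
$$\sum_{j=k+1}^{k+L}\sum_{Q\in\G_j}\beta_Q^2|Q|\le C(1+L\eta)E_k .$$
\end{lemma}

\begin{proof}
We work inside one cube $R\in\G_k$, normalize at $R$, and write $G=G_\xi$. For $Q\subset R$ we have $\epsilon_Q\le e(\xi,B_Q)$. The balls $B_Q\subset B_R$ of one generation have bounded overlap, which gives the first claim. The stopped cubes are disjoint, and on them the maximal function of $1_{B_R}\varphi(|G-I|)$ exceeds $\eta$. This gives the second claim.

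Write $G-I=F+F'$, where $F=(G-I)1_{B_R\cap\{|G|\le4\}}$. Then $\|F\|_2^2+\|F'\|_{L^1(B_R)}\le C\epsilon_R$. With \eqref{poinc} and $C_0$ large, this gives $\beta_R^2\le C\epsilon_R$.

Let $\eta_0$ be a small constant, and assume $\eta\le\eta_0$. In each generation, the good cubes $Q\subset R$ with $e(\xi,B_Q)>\eta_0$ have total volume at most $C\epsilon_R$. They satisfy $\beta_Q^2\le C\eta$, so they contribute at most $CL\eta\,\epsilon_R$ to the sum.

For the other good cubes, $T_Q$ is close to an orthogonal matrix by \eqref{orth}. Hence $|F'|\le C\varphi(|G_{T_Q\xi}-I|)$, and $F'$ is accounted for by the last term of \eqref{beta} if $C_0$ is large.

To treat $F$, let $s$ be the size of $Q$. Write $F=F_s+\Delta U_s$, where $F_s$ is the spectral projection of $F$ onto the eigenvalues in $[0,s^{-2}]$. By \eqref{poinc}, the test functions of \eqref{beta} satisfy
$$\Bigl|\int wF\Bigr|\le C\bigl(s^2\|\nabla F_s\|_{L^2(B_Q)}+\|\nabla U_s\|_{L^2(B_Q)}\bigr)\|\nabla w\|_2 .$$
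After rescaling, this reads
$$\beta_Q^2|Q|\le C\int_{B_Q}s^2|\nabla F_s|^2+s^{-2}|\nabla U_s|^2 .$$
For every $\lambda>0$, the sum of $\min(s^2\lambda,(s^2\lambda)^{-1})$ over all sizes $s$ is at most $C$. So these cubes contribute at most $C\|F\|_2^2\le C\epsilon_R$.
\end{proof}

\subsection{A smoothing operator}
Fix a generation $j$, and put
$$s=\theta^j,\qquad\Omega=\bigcup_{Q\in\G_j}Q,\qquad\Omega^+=\bigcup_{Q\in\G_j}B(x_Q,20s),\qquad G=G_\xi .$$
For $Q\in\G_j$, choose a smooth $\chi_Q$ with $1_{B(x_Q,20s)}\le\chi_Q\le1_{B(x_Q,30s)}$ and $|\nabla\chi_Q|\le1/s$. Put
$$H_Q=\frac{\int\chi_QG}{\int\chi_Q},\qquad H(x)=\frac{\sum_Q\chi_Q(x)H_Q}{\sum_Q\chi_Q(x)}\quad(x\in\Omega^+).$$
For a parameter $p=(z,H)$, with $z\in\R^n$ and $H$ positive definite, let
$$\psi_p(\zeta)=\bigl(1-s^{-2}(\zeta-z)\cdot H^{-1}(\zeta-z)\bigr)_+^{m}.$$
The constant $m\ge4$ is fixed in the proof of Lemma \ref{gradient}.

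Let $x\in\Omega^+$, and let $p$ be near $p(x)=(\xi(x),H(x))$. We restrict $\psi_p(\xi)$ to $B(x,3s)$ and extend it by zero. By Proposition \ref{quant}, it is supported in $B(x,2s)$. Let $Z_p=\int\psi_p(\xi)$, and let $[\,\cdot\,]_p$ be the mean for the density $\psi_p(\xi)/Z_p$. For a Lipschitz function $f$, define
$$a_p(f)=[G]_p^{-1}[d\xi(\nabla f)]_p,\qquad\Psi_p(f)=[f]_p+a_p(f)\cdot(z-[\xi]_p),\qquad \mathcal Sf(x)=\Psi_{p(x)}(f).$$
The operator $\mathcal S$ is linear, and it fixes the affine functions of $\xi$ exactly. Finally put
$$\overline G(x)=[G]_{p(x)},\qquad\nu(v)=|\overline G(x)^{-1/2}d\xi(v)|\quad(v\in S_x).$$

Neither $\mathcal S$ nor $\nu$ changes if $\xi$ is composed with an invertible matrix. To estimate them on $B(x_Q,20s)$, we may therefore normalize at $Q$. We do so until the end of this subsection, and write $\epsilon=\epsilon_Q$ and $b=\beta_Q+\epsilon_Q$. Thus $b\le C\sqrt\epsilon$, $|H_Q-I|\le C\sqrt\epsilon$ and $c\le Z_p\le C$.

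Let $w$ be Lipschitz and supported in $B(x_Q,80)$. Subtracting a multiple of $\chi_Q$ from $w$ and using \eqref{beta} and \eqref{poinc}, we get
\begin{equation}\label{weak}
\Bigl|\int w\,(G-H_Q)\Bigr|\le Cb\|\nabla w\|_2+C\epsilon\|w\|_\infty .
\end{equation}
Since $\xi$ is harmonic, for Lipschitz $u$ and for $\psi$ equal to $\psi_p$ or $\psi_p^{1+1/m}$ we have
\begin{equation}\label{ibp}
H_Q\int u\,\nabla\psi(\xi)=-\int\psi(\xi)\,d\xi(\nabla u)-\int(G-H_Q)\,u\nabla\psi(\xi).
\end{equation}
Taking $u=1$ and using \eqref{weak}, we get $\partial_zZ_p=O(b)$ and $z-[\xi]_p=O(b)$. This holds for all $|z-\xi(x_Q)|\le21$ and all $H$ near $I$, the kernel being taken on $B(x_Q,100)$. We also apply \eqref{weak} to $w=\psi_p(\xi)$ and to the neighbouring functions $\chi_{Q'}$. For $x,y\in B(x_Q,20)$ we obtain
\begin{equation}\label{slow}
|H(x)-H_Q|+|\nabla H(x)|+|\overline G(x)-H_Q|+|\xi(x)-[\xi]_{p(x)}|+|Z_{p(x)}-Z_{p(y)}|\le Cb .
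\end{equation}

\begin{lemma}\label{gradient}
There is a constant $c_1\in\,]0,\frac12]$ such that, with $\E_Q=\beta_Q\sqrt{\epsilon_Q}+\epsilon_Q^{1+c_1}$, every $1$-Lipschitz function $f$ satisfies $|\mathcal Sf-f|\le Cs$ on $B(x_Q,20s)$ and
\begin{equation}\label{grad}
d\mathcal Sf(v)\le1+\tfrac12\bigl(\nu(v)^2-1\bigr)-\tfrac14\bigl(\nu(v)-1\bigr)^2+C\E_Q
\end{equation}
for all unit vectors $v$ based in this ball.
\end{lemma}

\begin{proof}
Fix $x$, and let $p=p(x)$ and $a=a_p(f)$. Write $f=a\cdot\xi+{\rm const}+u$ with $[u]_p=0$. Then $[d\xi(\nabla u)]_p=0$. With $t^2=[|\nabla u|^2]_p$, this orthogonality gives
\begin{equation}\label{pyth}
a\cdot\overline G(x)a+t^2=[|\nabla f|^2]_p\le1 .
\end{equation}
In particular $|a|\le C$, which gives the bound on $\mathcal Sf-f$. On $B(x,3)$, the function $u$ has bounded energy and bounded H\"older norm.

Put $t'=t+\sqrt\epsilon$. By Proposition \ref{quant}, $|H(x)^{-1/2}(\xi y-\xi x)|$ and $d(x,y)$ differ by at most $\tau=C\epsilon^c$ on $B(x,3)$. So the weight $\omega=(1+\tau-d(x,\cdot))_+^m$ satisfies
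$$\psi_p(\xi)\le C\omega\le C\psi_p(\xi)+C\tau^m .$$
Fix $m$ so that $\tau^m\le C\epsilon$. Then \eqref{wpoinc} gives $[u^2]_p\le Ct'^2$.

As $m\ge4$, the first and second derivatives of $\psi_p$ are bounded by $C\sqrt{\psi_p}$. Also $|d\xi|^2\le C+C\varphi(|G-I|)$. Hence $w=u\nabla\psi_p(\xi)$ satisfies $\|w\|_2+\|\nabla w\|_2\le Ct'$. Since $w$ has bounded H\"older norm, $\|w\|_\infty\le Ct'^{\,2c_1}$ for some $c_1\in\,]0,\frac12]$. By \eqref{ibp} and \eqref{weak},
$$\Bigl|\int u\,\nabla\psi_p(\xi)\Bigr|\le C\Lambda,\qquad\text{where }\Lambda=bt'+\epsilon\,t'^{\,2c_1}.$$

Since $[u]_p=0$ and $a_p(u)=0$, a derivative $\partial$ with respect to the parameter satisfies, at $p(x)$,
$$Z_p\,\partial\Psi_p(u)=\int u\,\partial\psi_p(\xi)+(z-[\xi]_p)\cdot\overline G(x)^{-1}\int\partial\psi_p(\xi)\,d\xi(\nabla u).$$
The second term is $O(bt)$. The first is $O(\Lambda)$ for $\partial_z$ and $O(t')$ for $\partial_H$. As $|\nabla H|\le Cb$, we get $|d\mathcal Su(v)|\le C\Lambda(1+\nu)$. With \eqref{pyth}, this gives
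$$d\mathcal Sf(v)=a\cdot d\xi(v)+d\mathcal Su(v)\le\bigl(1-\tfrac12t^2\bigr)\nu+C\Lambda(1+\nu).$$

By Young's inequality and $b\le C\sqrt\epsilon$, we have $C\Lambda\le\frac16t^2+C\E_Q$. So for $\nu\ge\frac12$,
$$d\mathcal Sf(v)\le\nu+C\E_Q\,\nu\le\nu+\tfrac14(\nu-1)^2+C\E_Q .$$
For $\nu<\frac12$ the last bound also holds, because $C\Lambda(1+\nu)\le C\sqrt\eta\le\frac1{16}$. We conclude with the identity $\nu=1+\frac12(\nu^2-1)-\frac12(\nu-1)^2$.
\end{proof}

\subsection{The main inequality}
Let $\Sigma$ be the set of points of $\Omega^+$ within $3s$ of a cube of generation $j$ which is not in $\G_j$. It contains $\Omega^+\setminus\Omega$ up to a null set. Such a cube lies in a stopped cube of generation at most $j$, or outside $Q_0$. By \eqref{thin}, applied to the stopped cubes and to $Q_0$, the set $\Sigma$ is covered by at most $CY_j/s^n$ of the balls $B(x_Q,20s)$, $Q\in\G_j$. Hence
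\begin{equation}\label{layer}
\int_{S\Sigma}(1+\nu^2)\le CY_j .
\end{equation}
Put $\mathcal R_j=Y_j+\sum_{Q\in\G_j}\E_Q|Q|$. The next lemma shows that the first-order term of \eqref{grad} cancels on average.

\begin{lemma}\label{trace}
We have $\bigl|\int_{S\Omega}(\nu^2-1)\bigr|\le C\mathcal R_j$.
\end{lemma}

\begin{proof}
Put $F=\tr(\overline G^{-1}G)-n$, so that $F(x)=n\int_{S_x}(\nu^2-1)$. Put $l=\log\det\overline G$ and $k(x,y)=\psi_{p(x)}(\xi y)/Z_{p(x)}$. Let $x\in Q\in\G_j$, and normalize at $Q$. For $y\in B(x,3)$, \eqref{slow} gives
\begin{align*}
\tr\bigl(\overline G(x)^{-1}G(y)\bigr)-n&=F(y)+\tr\bigl(\overline G(x)^{-1}\overline G(y)\bigr)-n+O\bigl(b|G(y)-\overline G(y)|\bigr)\\
&=F(y)+l(y)-l(x)+O\bigl(b^2+b|G(y)-\overline G(y)|\bigr).
\end{align*}
The left side has integral zero against $k(x,y)\,dy$. By \eqref{slow} again, $|k(x,y)-k(y,x)|+|l(y)-l(x)|\le Cb$. Also $\int_{B(x,3)}|F|+|G-\overline G|\le C\sqrt\epsilon$. Therefore
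$$\int k(y,x)F(y)\,dy+\int\frac{k(x,y)+k(y,x)}2\bigl(l(y)-l(x)\bigr)dy=O(b\sqrt\epsilon)=O(\E_Q).$$

This relation does not depend on the normalization, and we integrate it over $x\in\Omega$. The quantity $\int_\Omega k(y,x)\,dx$ lies in $[0,1]$, and equals $1$ for $y\in\Omega\setminus\Sigma$. So the first term gives $\int_\Omega F+O(Y_j)$, by \eqref{layer}. The second integrand is antisymmetric. Only the pairs with $y\notin\Omega$ contribute to it, and they give $O(|\Sigma|)$.
\end{proof}

\begin{proposition}\label{main}
We have $E_{j+1}\le C\mathcal R_j$.
\end{proposition}

\begin{proof}
Let $\chi=(1-d(\cdot,\Omega)/s)_+$. For a $1$-Lipschitz function $f$, put $\tilde f=f+\chi(\mathcal Sf-f)$, so that $|\tilde f-f|\le Cs$.

Define $\mathcal N$ on $SM$ as the right side of \eqref{grad} over each $Q\in\G_j$, as $C(1+\nu^2)$ over $\Omega^+\setminus\Omega$, and as $1$ elsewhere. By Lemma \ref{gradient}, $(\tilde f\circ\gamma_v)'(t)\le\mathcal N(g^tv)$ for a.e.\ $t$. The function $\mathcal N$ does not depend on $f$. So for each $v$ we may take $f=d(\gamma_v(0),\cdot)$. Since $\gamma_v$ is minimizing on $[0,1]$,
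$$\int_0^1\bigl(\mathcal N(g^tv)-1\bigr)dt\ge-Cs .$$
The left side vanishes unless $v$ is based in $B(x_{Q_0},30)$. Integrating over $v$ gives $\int_{SM}(\mathcal N-1)\ge-Cs\ge-CY_j$. With Lemma \ref{trace} and \eqref{layer}, this yields
$$\int_{S\Omega^+}(\nu-1)^2\le C\mathcal R_j .$$

Let $Q'$ be a child of $Q\in\G_j$. By \eqref{sphere} and \eqref{slow},
$$\epsilon_{Q'}\le e(H_Q^{-1/2}\xi,B_{Q'})\le C\fint_{SB_{Q'}}(\nu-1)^2+C\E_Q .$$
It remains to sum over $Q'$.
\end{proof}

\subsection{Decay of the excess}

\begin{proposition}\label{power}
The numbers $\eta$ and $\delta$ can be chosen, in terms of $n$ and $A$, so that $E_k+\sigma_k\le C\theta^{ck}$ for all $k$, and $\sum_{k\ge1}\sigma_k\le\frac12|Q_0|$.
\end{proposition}

\begin{proof}
For $k<j\le k+L$ we have $E_{k+L+1}\le CE_{j+1}\le C\mathcal R_j$. We average over $j$. Lemma \ref{carleson} and the Cauchy--Schwarz inequality give
$$\frac1L\sum_{j=k+1}^{k+L}\sum_{Q\in\G_j}\E_Q|Q|\le C\bigl(L^{-1/2}+\eta^{c_1}\bigr)E_k,\qquad\sum_{j>k}Y_j\le CY_k+\frac C\eta E_k .$$
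Hence, for a constant $C_1$,
\begin{align*}
E_{k+L+1}&\le C_1\Bigl(\eta^{c_1}+\frac1{\sqrt L}+\frac1{L\eta}\Bigr)E_k+\frac{C_1}LY_k,\\
Y_{k+L+1}&\le\theta^{a_0L}Y_k+\frac{C_1}\eta E_k .
\end{align*}
Fix $\eta$ with $C_1\eta^{c_1}\le\frac18$, and then take $L$ large. The quantity $E_k+\frac\eta{4C_1}Y_k$ is then at least halved when $k$ increases by $L+1$. With Lemma \ref{carleson}, this proves the decay. Finally $\sum_{k\ge1}\sigma_k\le C\delta/\eta$, which is at most $\frac12|Q_0|$ for small $\delta$.
\end{proof}

\subsection{Conclusion}
Consider the cubes $Q$ such that $B_Q$ is small. Let $\vartheta(Q)$ be the infimum of $1$ and of the excesses of all charts on $B_Q$. Let $\Phi_k\le1$ be the supremum, over $M\in\M(n,A)$ and over such cubes $R$, of
$$\frac1{|R|}\sum_Q\vartheta(Q)|Q|,$$
where $Q$ runs over the descendants of $R$ which lie $k$ generations below it. We claim that $\Phi_k\le C\theta^{ck}$.

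By Proposition \ref{exist}, applied with a small multiple of $\delta$, the cube $R$ contains a cube $Q_0$ to which Proposition \ref{power} applies. It lies between $1$ and $k_1$ generations below $R$, where $k_1$ is a constant. Let $\mathcal F$ consist of the other subcubes of $R$ of the generation of $Q_0$, together with the stopped cubes of $Q_0$. Let $k(Q)\ge1$ be the generation of $Q\in\mathcal F$ relative to $R$. Then
$$\sum_{Q\in\mathcal F}|Q|\le(1-2c_2)|R|,\qquad\sum_{Q\in\mathcal F,\ k(Q)=k}|Q|\le C\theta^{c_3k}|R|$$
for constants $c_2,c_3>0$. So for a small constant $a\in\,]0,c_3[$ we have $\sum_{\mathcal F}|Q|\theta^{-ak(Q)}\le(1-c_2)|R|$.

A descendant of $R$ of relative generation $k\ge k_1$ is either a good cube of $Q_0$ or is contained in a cube of $\mathcal F$. If $\Phi_i\le C_*\theta^{ai}$ for all $i<k$, it follows that
$$\Phi_k\le C\theta^{c_3k}+(1-c_2)C_*\theta^{ak}.$$
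For $C_*$ large, the claim follows by induction.

Now let $r\le R\le i_M$ be as in Theorem \ref{reg}. Since $J\le C$, we may assume $r\le cR$. Cover $B(x,R)$, up to a null set, by boundedly many cubes of size comparable to $R$ whose associated balls are small. Consider their descendants $Q$ of size $s\in[r,r/\theta[$. By Proposition \ref{quant}, $\int_QJ(\cdot,r)\le C\vartheta(Q)^c|Q|$. The claim and H\"older's inequality finish the proof. \qed

\section{Proof of Theorems \ref{valp}, \ref{vecp} and \ref{GH}}\label{spectrum}

In this section $\|\cdot\|$ is the $L^2$ norm. As in \cite{BIK}, we pass through a nonlocal energy:
$$D_rf(x)=\frac{n+2}{\omega_nr^{n+2}}\int_{B(x,r)}|f(y)-f(x)|^2dy,\qquad\D_r(f)=\int_MD_rf .$$

\subsection{Non-concentration of the energy}

\begin{lemma}\label{conc}
Let $10r\le R\le i_M/10^3$, and let $w:M\to[0,C]$ have mean at most $\delta$ on each ball of radius $R$. Let $F$ be one of the functions $|\nabla f|^2$, $\fint_{B(\cdot,5r)}|\nabla f|^2$ and $D_rf$. Then
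$$\int wF\le C\delta^c\|\nabla f\|^2+CR^2\|\Delta f\|^2 .$$
\end{lemma}

\begin{proof}
Let $B$ have radius $R$. On $4B$ write $f=f_1+f_2$, with $f_1$ harmonic and $f_2\in H^1_0(4B)$. Then $F\le2F_1+2F_2$ on $B$, where $F_i$ corresponds to $f_i$. By \eqref{poinc},
$$\int_BF_2\le C\int_{4B}|\nabla f_2|^2\le CR^2\int_{4B}|\Delta f|^2,\qquad\int_BF_1^{p_0/2}\le C\int_{2B}|\nabla f_1|^{p_0}.$$
By H\"older's inequality and \eqref{holder}, $\int_BwF_1\le C\delta^c\int_{4B}|\nabla f|^2$. We sum over a cover with bounded overlap.
\end{proof}

Let $\ell\le i_M$ and $r\le c\ell$. With $R=\sqrt{r\ell}$, the lemma and Theorem \ref{reg} give
\begin{equation}\label{Jconc}
\int J(\cdot,r)F\le C(r/\ell)^c\bigl(\|\nabla f\|^2+\ell^2\|\Delta f\|^2\bigr).
\end{equation}

\subsection{An upper bound for the nonlocal energy}

\begin{proposition}\label{upper}
For $\ell\le i_M$, $r\le c\ell$ and $f\in H^2(M)$,
$$\D_r(f)\le\|\nabla f\|^2+C(r/\ell)^c\bigl(\|\nabla f\|^2+\ell^2\|\Delta f\|^2\bigr).$$
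\end{proposition}

\begin{proof}
Define $D_r'$ and $\D_r'$ as above, but integrate $|f(\exp_xv)-f(x)|^2$ over $\mathbb B_r$. By the Cauchy--Schwarz inequality along geodesics and Liouville's theorem, $\D_r'(f)\le\|\nabla f\|^2$; this is the computation of \cite[Section 3]{BIK}. Both $\D_r$ and $\D'_r$ are bounded by $Cr^{-2}\|\cdot\|^2$.

Let $\tau\le\frac1{10}$. Glue the means of $f$ on balls of radius $\tau r$ with a Lipschitz partition of unity, and call the result $f_\tau$. By \eqref{poinc}, $\|f-f_\tau\|\le C\tau r\|\nabla f\|$, and the Lipschitz constant $L(x)$ of $f_\tau$ on $B(x,r)$ satisfies $L(x)^2\le C\tau^{-n}\fint_{B(x,5r)}|\nabla f|^2$. By the definition of $J$,
$$D_rf_\tau(x)\le D'_rf_\tau(x)+CJ(x,r)L(x)^2 .$$
Replacing $f$ by $f_\tau$ changes $\sqrt{\D_r}$ and $\sqrt{\D'_r}$ by at most $C\tau\|\nabla f\|$. With \eqref{Jconc}, we get
$$\D_r(f)\le(1+C\tau)\|\nabla f\|^2+C\tau^{-n}(r/\ell)^c\bigl(\|\nabla f\|^2+\ell^2\|\Delta f\|^2\bigr).$$
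We take for $\tau$ a small power of $r/\ell$.
\end{proof}

\subsection{An interpolation map}

\begin{proposition}\label{lower}
For $\ell\le i_M$ and $r\le c\ell$, there is a linear map $W:L^2(M)\to H^1(M)$ such that
$$\|\nabla Wu\|^2\le\bigl(1+C(r/\ell)^c\bigr)\D_r(u),\qquad\|Wu-u\|^2\le C\ell^2\D_r(u).$$
\end{proposition}

\begin{proof}
We start from the kernel of \cite{BIK}. Let $W_0u(x)$ be the mean of $u$ for the weight $(r^2-d(x,\cdot)^2)_+$, and let $Z(x)$ be the total mass of this weight. Then $|W_0u-u|^2\le Cr^2D_ru$, and
$$\nabla W_0u(x)=\frac2{Z(x)}\int_{B(x,r)}\bigl(u(y)-W_0u(x)\bigr)\exp_x^{-1}y\,dy .$$
Put $V=\omega_nr^{n+2}/(n+2)$ and $J=J(x,r)$. We have $Z\ge cV$. For each unit vector $v$, the definition of $J$ gives
$$Z=2V(1+O(J)),\quad\int_{B(x,r)}\exp_x^{-1}y\,dy=O(Jr^{n+1}),\quad\int_{B(x,r)}\langle\exp_x^{-1}y,v\rangle^2dy=V(1+O(J)).$$
The second relation lets us replace $W_0u(x)$ by $u(x)$ in the formula for the gradient. The Cauchy--Schwarz inequality then gives $|\nabla W_0u|\le(1+CJ)\sqrt{D_ru}$.

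The energy of $u$ might concentrate where $J$ is large. So we set $W=\Pi W_0$, where $\Pi$ is the spectral projection onto $[0,\ell^{-2}]$. For $f=Wu$ we have $\ell\|\Delta f\|\le\|\nabla f\|$, and \eqref{Jconc} gives
$$\|\nabla f\|^2=\int\langle\nabla f,\nabla W_0u\rangle\le\|(1+CJ)\nabla f\|\sqrt{\D_r(u)}\le\bigl(1+C(r/\ell)^c\bigr)\|\nabla f\|\sqrt{\D_r(u)} .$$
Finally $\|f-W_0u\|\le\ell\|\nabla W_0u\|\le C\ell\sqrt{\D_r(u)}$.
\end{proof}

\subsection{Approximation of the eigenvalues and eigenfunctions}
Both operators in \eqref{resolvent} have norm at most $1$, so we may assume $h\le c\rho$ and $\rho\le c\ell$. By Jensen's inequality and the triangle inequality,
$$q_\Gamma(Pf)\le(1+Ch/\rho)\D_{\rho+2h}(f),\qquad\D_{\rho-2h}(u)\le(1+Ch/\rho)q_\Gamma(u)\quad(u\in\R^N).$$
Each $V_i$ lies in a ball of radius $2h$ centred on a fixed maximal $h$-separated set. So \eqref{poinc} gives $\|f-Pf\|\le Ch\|\nabla f\|$.

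Let $\|g\|=1$. The quadratic forms of the two operators in \eqref{resolvent}, evaluated at $g$, are
\begin{align*}
m_M&=\max_{f\in H^1}\ 2\langle f,g\rangle-\|f\|^2-\ell^2\|\nabla f\|^2,\\
m_\Gamma&=\max_{u\in\R^N}\ 2\langle u,g\rangle-\|u\|^2-\ell^2q_\Gamma(u).
\end{align*}
The first maximizer satisfies $\|f\|+\ell\|\nabla f\|+\ell^2\|\Delta f\|\le3$. Testing with $u=Pf$ and using Proposition \ref{upper}, we get $m_\Gamma\ge m_M-C(h/\rho+(\rho/\ell)^c)$.

The second maximizer satisfies $\|u\|^2+\ell^2q_\Gamma(u)\le1$. We test with $f=Wu$, where $W$ is given by Proposition \ref{lower} for $r=\rho-2h$, with $\sqrt{\rho\ell}$ in place of $\ell$. This gives $m_M\ge m_\Gamma-C(h/\rho+(\rho/\ell)^c)$. The operators are self-adjoint, so \eqref{resolvent} follows.

Since $\lambda_1(M)\ge c\,i_M^{-2}$, we may take $\ell=c\lambda_k(M)^{-1/2}$. By the min-max principle, the $k$th eigenvalues of the two operators differ by at most $C\varepsilon_k$. This proves Theorem \ref{valp}. Under the gap assumption of Theorem \ref{vecp}, the $k$th and $(k+1)$th eigenvalues of $(1+\ell^2\Delta)^{-1}$ differ by at least $c\gamma$. The Davis--Kahan inequality gives the estimate on the projections. \qed

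\subsection{Continuity of the spectrum}
Let $\epsilon=d_{GH}(M,M')>0$ and $k\geq1$. Put $\ell=c\lambda_k(M)^{-1/2}$. The diameters of $M$ and $M'$ are comparable, so $\ell\le\min(i_M,i_{M'})$ for a suitable $c$. Put
$$t=(\epsilon/\ell)^{1/3},\qquad s=t^2\ell,\qquad r=t\ell,\qquad R=\sqrt t\,\ell .$$
Choose a metric on $M\sqcup M'$ for which each part is $2\epsilon$-dense in the other. For $x'\in M'$ and $x\in M$, define
$$Tf(x')=\fint_{M\cap B(x',s)}f,\qquad w(x)=\int_{M'\cap B(x,s)}\frac{dx'}{|M\cap B(x',s)|}\le C .$$
If $d(x,x')\le3\epsilon$, then
$$\Bigl|\frac{|M\cap B(x',s)|}{\omega_ns^n}-1\Bigr|\le C\bigl(t+J(x,s-3\epsilon)+J(x,s+3\epsilon)\bigr),$$
and the same holds with $M$ and $M'$ exchanged. We average over such pairs and apply Theorem \ref{reg} to both manifolds. It follows that $|w-1|$ has mean at most $Ct^c$ on balls of radius $R$.

Let $f$ be in the span of the first $k+1$ eigenfunctions of $M$, with $\|f\|=1$. By \eqref{poinc} at the scales $s$ and $R$,
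$$\|Tf\|^2\ge\int wf^2-Cs^2\|\nabla f\|^2\ge1-Ct^c .$$
By Jensen's inequality and the bound $|w(x)w(y)-1|\le C|w(x)-1|+C|w(y)-1|$,
$$\D_r(Tf)\le(1+Ct)\D_{r+2s}(f)+C\int|w-1|D_{r+2s}f .$$
By Proposition \ref{upper} and Lemma \ref{conc}, this is at most $(1+Ct^c)\lambda_k(M)$.

Let $W$ be the map of Proposition \ref{lower} on $M'$, with $R$ in place of $\ell$. The functions $WTf$ form a space of dimension $k+1$, and the min-max principle gives $\lambda_k(M')\le(1+Ct^c)\lambda_k(M)$. We can now exchange $M$ and $M'$, which proves Theorem \ref{GH}. \qed

\section{The case of surfaces}

We use E.~Hopf's integration of the Jacobi equation. Bangert and Emmerich \cite{BE} applied this method to area growth at infinity.

\begin{proposition}\label{surf}
A closed surface with area at most $Vi_M^2$ belongs to $\M(2,A)$, where $A$ depends only on $V$.
\end{proposition}

\begin{proof}
Normalize $i_M=4$. The diameter is bounded by \eqref{ahlfors} and a packing argument.

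Let $f\in H^1$ be supported in $B(x,2)$, and let $\kappa$ be the Gauss curvature. Geodesic arcs contained in this ball are minimizing, so $\int\kappa f^2\le\int f'^2$ along each of them. Integration against the Liouville measure gives $\int_M\kappa f^2\le\frac12\int_M|\nabla f|^2$. For radial $f$, with $L(t)$ the length of $\partial B(x,t)$, this reads
$$-\int_0^2L''f^2\,dt\le\frac12\int_0^2Lf'^2\,dt .$$
Given $r<1$, take $f=(t/r)^{1/3}$ on $[0,r]$, $f=1$ on $[r,1]$, and a fixed smooth cutoff on $[1,2]$. Two integrations by parts give
$$\frac{2L(r)}{3r}\le\int_0^rL\bigl((f^2)''+\tfrac12f'^2\bigr)dt+CV,$$
with $C$ an absolute constant. The integrand is negative, since $-\frac29+\frac1{18}<0$. Thus $L(r)\le CVr$, and $|B(x,r)|\le CVr^2$ for all $r>0$.
\end{proof}

\end{document}
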